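# The corona theorem for Banach-space-valued data, by the maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rutsky proved that the corona theorem holds for data in any Banach lattice of sequences with order continuous norm. His proof uses a fixed point theorem and a selection theorem to reduce the problem to Uchiyama's difficult corona theorem for $\ell^\infty$. We give a short direct proof that assumes no corona theorem, not even Carleson's. Its tools are the Hahn–Banach theorem, weak\* compactness and the maximum principle. The proof works in every Banach space and gives solutions of norm $O(\delta^{-2}\log(2/\delta))$, the best order known for Hilbert space.

## 1. Introduction

Let $\mathbb D$ be the unit disc and $\mathbb T$ the unit circle. Let $X$ be a complex Banach space and $0<\delta<1$. A *$\delta$-datum* in $X$ is a holomorphic function $f:\mathbb D\to X$ with
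$$\delta\le\|f(z)\|\le1\qquad(z\in\mathbb D).$$
A *solution* for $f$ is a bounded holomorphic function $g:\mathbb D\to X^*$ with $\langle f(z),g(z)\rangle=1$ for all $z$. Its norm is $\sup_z\|g(z)\|$.

A *Banach lattice on $\mathbb Z$* is a Banach space $E$ of sequences such that $x\in E$ and $|y|\le|x|$ imply $y\in E$ and $\|y\|\le\|x\|$. Its norm is *order continuous* if $\|x^{(n)}\|\to0$ whenever $x^{(n)}\to0$ coordinatewise and $\sup_n|x^{(n)}|\in E$. The *order dual* $E'\subset E^*$ consists of the sequences $y$ with
$$\|y\|_{E'}=\sup_{\|x\|\le1}\sum_j|x_jy_j|<\infty ,$$
acting by $\langle x,y\rangle=\sum_jx_jy_j$. Our aim is a simple proof of the following theorem.

**Theorem 1** (Rutsky [8]). *Let $E$ be a Banach lattice on $\mathbb Z$ with order continuous norm. Every $\delta$-datum in $E$ has an $E'$-valued solution whose norm is bounded by a constant depending only on $\delta$.*

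### Previous results

For finitely many functions this is Carleson's corona theorem [2]. Rosenblum, Tolokonnikov and Uchiyama obtained the case $E=\ell^2$ by Wolff's $\bar\partial$-method; see [7, Appendix 3]. For $\ell^2$, the best known order of the bound as $\delta\to0$ is $\delta^{-2}\log(1/\delta)$, due to Uchiyama [12]; see also Treil and Wick [11]. Treil [10] showed that it cannot be better than $\delta^{-2}\log\log(1/\delta)$.

Uchiyama [12] also settled the case $E=\ell^\infty$, by an involved argument based on Carleson's original proof. Kislyakov [4] used interpolation of Hardy-type spaces to treat a class of lattices that includes $\ell^p$, $1\le p<\infty$.

The simplest proof of Theorem 1 known to me is Rutsky's. It takes Uchiyama's $\ell^\infty$ theorem as given and transfers it to $E$. The transfer uses finite-dimensional approximation, lattice factorization, Michael's selection theorem and the Fan–Kakutani fixed point theorem. The resulting bound is $c_1\delta^{-c_2}$ in general, and $c\,\delta^{-q}(\log(1/\delta))^{q/2}$ for $q$-concave lattices with $q\ge2$ and small $\delta$. Later work on the related problem of ideals [14, 5] also relies on fixed point theorems.

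### What is new

We prove the following stronger statement directly.

**Theorem 2.** *Let $X$ be any complex Banach space. Every $\delta$-datum in $X$ has a solution of norm at most*
$$C(\delta)=\frac2\delta+\frac{16}{\delta^2}\log\frac2\delta .$$

Section 2 contains the complete proof of Theorems 2 and 1. It replaces both parts of the earlier proof, the transfer argument and Uchiyama's theorem. It uses no $\bar\partial$-equation, Carleson measure, contour construction or Green's formula. To my knowledge the proof is new, and so is the bound of order $\delta^{-2}\log(2/\delta)$ for general norms.

Section 3 is not needed for Theorems 1 and 2. It gives a short proof of Rutsky's transfer theorem itself, with his constants, and a remark on weakening order continuity.

Several ingredients have precedents. Dualizing to an $L^1$ inequality is standard in this subject. The $2\times2$ determinants in Step 1 below are those of the Koszul complex, used in the corona problem by Hörmander [3]. The idea of using one scalar function until it becomes small, and then switching to another, comes from Varopoulos's stopping-time approach [13]. Here a pointwise maximum does the switching. Other proofs of the classical theorem based on subharmonicity, through analytic multifunctions, are due to Berndtsson and Ransford [1] and Słodkowski [9].

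## 2. The proof

Integrals are taken over $\mathbb T$ with respect to normalized arc length. Call a function *regular* if it is holomorphic in a neighbourhood of $\overline{\mathbb D}$. A *test pair* $(h,k)$ consists of a smooth function $h:\mathbb T\to\mathbb C$ and a regular $X$-valued function $k$ with $k(0)=0$.

### 2.1. The main inequality

**Lemma 3.** *For every regular $\delta$-datum $f$ and every test pair $(h,k)$, the inequality*
$$\Big|\int h\Big|\le C\int\|hf+k\| \tag{1}$$
*holds with $C=C(\delta)$.*

The idea is as follows. If a single functional $\xi$ in the unit ball of $X^*$ satisfied $|\xi\circ f|\ge\delta/2$ on the whole disc, then (1) would follow from the mean value property of $(\xi\circ k)/(\xi\circ f)$. In general we take a maximum over $\xi$ of the real parts of these quotients. An added subharmonic term keeps the maximum away from small denominators.

*Proof.* Put $F=hf+k$ on $\mathbb T$ and fix $\varepsilon>0$. Approximate $\log(\|F\|+\varepsilon)$ uniformly on $\mathbb T$ by the real part of a polynomial $q$, so closely that $w=|e^{q}|$ satisfies
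$$\|F\|<w<\|F\|+2\varepsilon\quad\text{on }\mathbb T. \tag{2}$$
Let $B$ be the closed unit ball of $X^*$, which is compact in the weak\* topology. For $\xi\in B$ write $f_\xi=\xi\circ f$, and similarly $k_\xi$ and $F_\xi$. Fix $A,\alpha>0$ such that
$$A\big(\delta^\alpha-(\delta/2)^\alpha\big)>4/\delta^2. \tag{3}$$
Define
$$K=\{(z,\xi)\in\overline{\mathbb D}\times B:\ |f_\xi(z)|\ge\delta/2\},$$
$$\Phi(z,\xi)=\operatorname{Re}\frac{k_\xi(z)}{f_\xi(z)}+A\,w(z)\,|f_\xi(z)|^\alpha,
\qquad
U(z)=\max_{\xi:\,(z,\xi)\in K}\Phi(z,\xi).$$

Since $f$ and $k$ are norm continuous, $f_\xi(z)$ and $k_\xi(z)$ are jointly continuous on $\overline{\mathbb D}\times B$. Thus $K$ is compact and $\Phi$ is continuous on $K$. For each $z\in\overline{\mathbb D}$ some $\eta\in B$ has $|f_\eta(z)|=\|f(z)\|\ge\delta$, so the maximum defining $U(z)$ exists. Each set $\{U\ge t\}$ is the projection of the compact set $\{\Phi\ge t\}\cap K$. Hence $U$ is upper semicontinuous on $\overline{\mathbb D}$.

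**Step 1: every $\xi$ attaining the maximum $U(z)$ has $|f_\xi(z)|>\delta/2$.**

For any $\xi,\eta\in B$ we have, on $\mathbb T$,
$$|k_\xi f_\eta-k_\eta f_\xi|=|F_\xi f_\eta-F_\eta f_\xi|\le2w .$$
The maximum modulus principle, applied to $e^{-q}(k_\xi f_\eta-k_\eta f_\xi)$, gives
$$|k_\xi f_\eta-k_\eta f_\xi|\le 2w\quad\text{on }\overline{\mathbb D}.$$
Suppose that $|f_\xi(z)|=\delta/2$, and choose $\eta\in B$ with $|f_\eta(z)|\ge\delta$. Then
$$\Big|\frac{k_\xi(z)}{f_\xi(z)}-\frac{k_\eta(z)}{f_\eta(z)}\Big|\le\frac{4w(z)}{\delta^2}.$$
Therefore, by (3),
$$\Phi(z,\eta)-\Phi(z,\xi)\ge w(z)\Big(A\big(\delta^\alpha-(\delta/2)^\alpha\big)-\frac4{\delta^2}\Big)>0 .$$
So $\xi$ does not attain the maximum.

**Step 2: $U$ is subharmonic in $\mathbb D$.**

Let $z_0\in\mathbb D$ and choose $\xi$ attaining the maximum $U(z_0)$. By Step 1, $|f_\xi|>\delta/2$ in a neighbourhood of $z_0$. In that neighbourhood $U\ge\Phi(\cdot,\xi)$, with equality at $z_0$. The function $\Phi(\cdot,\xi)$ is subharmonic there: its first term is harmonic, and its second is $A$ times the exponential of the harmonic function $\operatorname{Re}q+\alpha\log|f_\xi|$. So for all small $r>0$,
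$$U(z_0)=\Phi(z_0,\xi)\le\int_0^{2\pi}\Phi(z_0+re^{it},\xi)\,\frac{dt}{2\pi}\le\int_0^{2\pi} U(z_0+re^{it})\,\frac{dt}{2\pi}.$$

**Step 3: comparison of the centre with the boundary.**

Since $k(0)=0$, we have $U(0)\ge0$. On $\mathbb T$ we have $k_\xi/f_\xi=-h+F_\xi/f_\xi$. As $|F_\xi|\le w$ and $\delta/2\le|f_\xi|\le1$ for the admissible $\xi$, this gives
$$U\le-\operatorname{Re}h+(2/\delta+A)\,w\quad\text{on }\mathbb T .$$
By the maximum principle, $U$ is bounded above in $\mathbb D$ by the Poisson integral of the right-hand side. Evaluating at $0$, we get
$$\operatorname{Re}\int h\le(2/\delta+A)\int w\le(2/\delta+A)\Big(\int\|F\|+2\varepsilon\Big).$$
Let $\varepsilon\to0$, and multiply $(h,k)$ by a unimodular constant that makes $\int h\ge0$. This proves (1) with $C=2/\delta+A$.

It remains to choose the parameters. The choice $\alpha=1$, $A=9/\delta^3$ satisfies (3) and already suffices for Theorem 1. To obtain $C(\delta)$, take $\alpha=1/\log(2/\delta)$ and $A=16/(\alpha\delta^2)$. Then $(\delta/2)^\alpha=1/e$, and (3) holds because
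$$A\,\frac{2^\alpha-1}{e}\ge\frac{16\log2}{e\,\delta^2}>\frac4{\delta^2}.\qquad\square$$

### 2.2. Duality

**Lemma 4.** *Fix $X$, $\delta$ and $C$. Suppose that (1) holds for all regular $\delta$-data and all test pairs. Then every $\delta$-datum in $X$ has a solution of norm at most $C$.*

*Proof.* First let $f$ be regular. By (1), the map $hf+k\mapsto\int h$ is a well-defined linear functional on a subspace of $C(\mathbb T,X)$. By the Hahn–Banach theorem it extends to a linear functional $\Lambda$ on $C(\mathbb T,X)$ with $|\Lambda(G)|\le C\int\|G\|$.

Write $\zeta$ for the variable on $\mathbb T$. For $z\in\mathbb D$ the Poisson kernel is
$$P_z(\zeta)=h_z(\zeta)+\sum_{n\ge1}\bar z^n\zeta^n,\qquad\text{where}\quad h_z(\zeta)=\sum_{n\ge0}z^n\bar\zeta^n=\frac{\zeta}{\zeta-z}.$$
Define $g(z)\in X^*$ by $\langle x,g(z)\rangle=\Lambda(P_zx)$. Then $\|g(z)\|\le C$. Since $\Lambda(\zeta^nx)=0$ for $n\ge1$,
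$$\langle x,g(z)\rangle=\Lambda(h_zx)=\sum_{n\ge0}z^n\Lambda(\bar\zeta^nx).$$
So $g$ is a power series whose coefficients lie in the ball $CB$, and in particular $g$ is holomorphic. For fixed $z$,
$$h_z(\zeta)f(z)=h_z(\zeta)f(\zeta)+k(\zeta),\qquad\text{where}\quad k(\zeta)=-\zeta\,\frac{f(\zeta)-f(z)}{\zeta-z}.$$
Here $(h_z,k)$ is a test pair. Hence $\langle f(z),g(z)\rangle=\int h_z=1$.

For a general datum $f$, apply this to $f(rz)$, $0<r<1$, to get solutions $g_r(z)=\sum_na_n(r)z^n$ of norm at most $C$. The product $(CB)^{\mathbb N}$ is compact, so along some net $r\to1$ every $a_n(r)$ has a weak\* limit $a_n\in CB$. Put $g(z)=\sum_na_nz^n$. Then $g_r(z)\to g(z)$ weak\* for each $z\in\mathbb D$, so $\|g(z)\|\le C$. Finally,
$$|\langle f(z),g_r(z)\rangle-1|\le C\,\|f(z)-f(rz)\|\to0,$$
so $\langle f(z),g(z)\rangle=1$. $\square$

### 2.3. Proof of Theorems 2 and 1

Lemmas 3 and 4 together give Theorem 2.

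Now let $E$ be a Banach lattice on $\mathbb Z$ with order continuous norm. For each $x\in E$, the truncations $x\mathbf 1_{[-N,N]}$ converge to $x$ in norm. So every functional in $E^*$ has the form $x\mapsto\sum_jx_jy_j$. Changing the arguments of the $x_j$ shows that its norm is $\|y\|_{E'}$. Thus $E^*=E'$ isometrically, and Theorem 1 is the case $X=E$ of Theorem 2, with constant $C(\delta)$. $\square$

It makes no difference if the datum in Theorem 1 is only assumed holomorphic coordinatewise. It is then a bounded pointwise norm limit of its truncations, and hence holomorphic as an $E$-valued function by Cauchy's formula.

## 3. Complements

### 3.1. The transfer theorem without fixed points

Rutsky deduces Theorem 1 from the following result, taking $E_0=\ell^\infty$. It too follows quickly from Lemma 4. No fixed point is needed because, in the dual problem, the factorization of the datum may depend on the test pair.

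For lattices $E_0,E_1$, the product $E_0E_1$ is the set of coordinatewise products, with
$$\|x\|=\inf\{\|a\|_{E_0}\|v\|_{E_1}:x=av\}.$$

**Theorem 5** (Rutsky [8]). *Let $E_0$, $E_1$ and $E=E_0E_1$ be Banach lattices on $\mathbb Z$, and let $E$ have order continuous norm. Suppose that every $(\delta/2)$-datum in $E_0$ has an $E_0'$-valued solution of norm at most $C$. Then every $\delta$-datum in $E$ has an $E'$-valued solution of norm at most $C$.*

*Proof.* Since $E^*=E'$, by Lemma 4 it suffices to prove (1) for $X=E$. Let $f$ be a regular $\delta$-datum and $(h,k)$ a test pair. Put $F=hf+k$ and choose $w$ as in (2). On $\mathbb T$ the functions $f$ and $F/w$ are smooth, with $\max\|f\|\le1$ and $\max\|F/w\|<1$.

Any smooth $G:\mathbb T\to E$ satisfies the coordinatewise inequality
$$|G(\zeta)-G(\zeta')|\le|\zeta-\zeta'|\sum_n|n|\,|\widehat G(n)|,$$
where the series converges in $E$. So we can cut $\mathbb T$ into finitely many arcs $I$ such that $|f|\le x_I$ and $|F|\le wy_I$ on $I$, where $x_I,y_I\in E$ and $\|x_I\|+\|y_I\|<2$.

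Write $x_I=a_Is_I$ and $y_I=b_It_I$ with nonnegative factors satisfying
$$\|a_I\|_{E_0}\le1,\qquad\|b_I\|_{E_0}\le1,\qquad\|s_I+t_I\|_{E_1}<2 .$$
Put $v_I=s_I+t_I+\tau\sum_J(s_J+t_J)$, with $\tau>0$ so small that $\|v_I\|_{E_1}\le2$ for all $I$. Then
$$|f|\le a_Iv_I,\qquad|F|\le w\,b_Iv_I\qquad\text{on }I. \tag{4}$$
The $v_I$ have a common support $S$, outside which the coordinates of $f$, $F$ and $k$ vanish. Below, $j$ ranges over $S$, and sequences are extended by zero.

Let $\psi_j$ be the outer function with modulus $v_{I,j}$ on each arc $I$. Both $\psi_j$ and $1/\psi_j$ are bounded. Put $\varphi_j=f_j/\psi_j$ and $\omega_I(z)=\int_IP_z$. The Poisson formula gives
$$|\varphi(z)|\le\sum_I\omega_I(z)\,a_I,\qquad|\psi(z)|\le\sum_I\omega_I(z)\,v_I .$$
Hence $\|\varphi(z)\|_{E_0}\le1$ and $\delta\le\|f(z)\|_E\le2\|\varphi(z)\|_{E_0}$. The Taylor coefficients of $\varphi$ are dominated by $\sum_Ia_I$, so $\varphi$ is holomorphic as an $E_0$-valued function. Thus $\varphi$ is a $(\delta/2)$-datum in $E_0$.

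Let $\gamma$ be an $E_0'$-valued solution for $\varphi$ of norm at most $C$, and put $g_j=\gamma_j/\psi_j\in H^\infty$. By Fatou's lemma, the bounds $\sum_ja_{I,j}|\gamma_j|\le C$ and $\sum_jb_{I,j}|\gamma_j|\le C$ pass from $\mathbb D$ to almost every point of $\mathbb T$. By (4),
$$\sum_j|f_jg_j|\le C,\qquad\sum_j|F_jg_j|\le Cw\qquad\text{a.e. on }\mathbb T .$$
The first bound shows that $\sum_jf_jg_j$ converges in $H^1$. Its sum is $1$ in $\mathbb D$, and hence a.e. on $\mathbb T$. Since $\int k_jg_j=0$ for each $j$,
$$\Big|\int h\Big|=\Big|\sum_j\int hf_jg_j\Big|=\Big|\sum_j\int F_jg_j\Big|\le C\int w .$$
Letting $\varepsilon\to0$ in (2) proves (1). $\square$

### 3.2. Weakening order continuity

Order continuity entered Section 2 only to identify $E^*$ with $E'$. Without it, Theorem 2 gives an $E^*$-valued solution. Rutsky [8] asked whether the assumption can be weakened for $E'$-valued solutions. It can, if one is willing to quote Uchiyama's theorem [12], which we use only in this remark:

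> If $\varphi_1,\varphi_2,\dots$ are holomorphic in $\mathbb D$ and $\delta\le\sup_n|\varphi_n|\le1$ there, then there are holomorphic functions $u_n$ with $\sum_nu_n\varphi_n=1$ and $\sum_n|u_n|\le M(\delta)$, where $M(\delta)$ depends only on $\delta$.

Suppose only that $E'$ is *norming*, that is, $\|x\|=\sup\{|\langle x,y\rangle|:\|y\|_{E'}\le1\}$ for all $x\in E$. This holds if the norm is order continuous, and also if $E$ has the Fatou property [6, §1.b]. Let $f$ be a $\delta$-datum in $E$. Since $f(\mathbb D)$ is separable, there are $y^{(1)},y^{(2)},\dots$ in the unit ball of $E'$ with $\|f(z)\|=\sup_n|\langle f(z),y^{(n)}\rangle|$ for all $z$. Apply Uchiyama's theorem to $\varphi_n=\langle f,y^{(n)}\rangle$. Then $g=\sum_nu_ny^{(n)}$ is an $E'$-valued solution of norm at most $M(\delta)$.

With $X^*$ in place of $E'$, the same argument derives the existence statement of Theorem 2 from Uchiyama's theorem. The point of Section 2 is that this deep input is unnecessary.
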